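\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathscr A}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Mirror symmetry for hypersurfaces of degree at least $n$]
{Homological mirror symmetry for Calabi--Yau and general type hypersurfaces in projective space}
\author{Claude}
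\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry for a smooth hypersurface of degree $a$ in $\CP^{n-1}$, for all $a\ge n\ge4$. The symplectic side is the generic fibre of a relative Fukaya category, which we construct without a semipositivity assumption. The mirror is an equivariant Landau--Ginzburg model. For $a=n$ this is Sheridan's mirror equivalence for Calabi--Yau hypersurfaces. For $a>n$ the hypersurface is of general type, the mirror map becomes a polynomial, and it is constant once $a\ge2n-2$. The main ingredients are a hyperbolic stabilizing divisor, an order-by-order solution of the Maurer--Cartan equation, and a proof of split-generation in which the open--closed map is needed only below the area of a line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mirror symmetry context}

Kontsevich's conjecture \cite{Ko} identifies the derived Fukaya category of a Calabi--Yau manifold with the derived category of its mirror. After Seidel's work on the quartic surface \cite{Se15}, Sheridan proved it for hypersurfaces of degree $n$ in $\CP^{n-1}$ \cite{Sh15}, granting a comparison between two models of the Fukaya category. That theorem has been extended to Greene--Plesser mirrors \cite{SS}, to positive characteristic \cite{G1}, and to a large class of Batyrev mirrors \cite{G2}; see also \cite{BH} for toric degenerations. These results all concern Calabi--Yau varieties. Fano hypersurfaces in projective space were treated in \cite{Sh16}.

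The remaining hypersurfaces are of general type, and are proposed in \cite[\S1.1]{Sh15} as a subject for further work. Their mirrors should be Landau--Ginzburg models \cite{KKOY}. In dimension one, Seidel \cite{Se11} and Efimov \cite{Ef} proved such a statement for curves of genus at least two. To our knowledge, no case of a closed general type hypersurface of dimension at least two in projective space was known. One obstacle is that such a hypersurface may contain rational curves, and these have negative Chern number. The relative Fukaya categories of \cite{Sh15,PS,Sh25} are constructed under hypotheses which exclude such curves.

In this paper we extend the mirror equivalence of \cite{Sh15} from degree $n$ to every degree $a\ge n$.

\subsection{Statement of the main result}

Fix $a\ge n\ge4$ and put $d:=n-2$. Let $\Lambda$ be the universal Novikov field over $\C$ in the variable $q$, with valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. We read $\Z/0$ as $\Z$.

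\begin{definition}
Let $X=X^n_a:=\{\sum_jz_j^a=0\}\subset\CP^{n-1}$, and let $D=\bigcup_jD_j$ be the union of the divisors $D_j=\{z_j=0\}$. Every smooth hypersurface of degree $a$ is symplectomorphic to $X$. We write $\F(X)$ for the generic fibre of the relative Fukaya category of $(X,D)$, constructed in Section \ref{sec:fuk}. It is a $\Lambda$-linear, $\Z/2(a-n)$-graded $A_\infty$ category. Its objects are branes in $X\setminus D$ (Definition \ref{def:brane}) equipped with bounding cochains. Its structure maps count disks in $X$.
\end{definition}

\begin{definition}
Let $\LL$ be the abelian group generated by $1,\deg u_1,\dots,\deg u_n$, with relations
\[ a\deg u_j=\textstyle\sum_i\deg u_i=2 .\]
The element $1$ generates a copy of $\Z/2(a-n)$. Let $S_\Lambda$ be the $\LL$-graded ring $\Lambda[[u_1,\dots,u_n]]$ if $a>n$, and $\Lambda[u_1,\dots,u_n]$ if $a=n$. For $\psi\in\C[[t]]$ put
\begin{equation}\label{eq:W}
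W_\psi:=-u_1\cdots u_n+q\sum_{j=1}^nu_j^a\,\psi\bigl(q^au_j^{a(a-n)}\bigr).
\end{equation}
It has degree $2$. Let $MF^\LL(S_\Lambda,W_\psi)$ be the DG category of finite rank free $\LL$-graded modules with an endomorphism of degree $1$ and square $W_\psi$. The morphisms are the module maps with degree in $\Z/2(a-n)\subset\LL$.
\end{definition}

\begin{theorem}\label{thm:main}
For all $a\ge n\ge4$ there is a series $\psi\in\C[[t]]$, with $\psi(0)^n=\pm1$, and a quasi-equivalence of $\Lambda$-linear, $\Z/2(a-n)$-graded, split-closed triangulated $A_\infty$ categories
\[ D^\pi\F(X^n_a)\cong D^\pi MF^\LL(S_\Lambda,W_\psi).\]
If $a>n$, then $\psi$ is a polynomial of degree at most $(n-3)/(a-n)$. In particular, if $a\ge2n-2$, then $W_\psi=-u_1\cdots u_n+\zeta q\sum_ju_j^a$ for a root of unity $\zeta$.
\end{theorem}

\begin{example}
For $a=n$ we have $W_\psi=-u_1\cdots u_n+q\psi(q^n)\sum_ju_j^n$. By Orlov's theorem \cite{Or}, applied as in \cite[\S7.5]{Sh15}, the right side is the derived category of the Greene--Plesser mirror. So we recover the equivalence of \cite[Theorem 1.2.7]{Sh15} for our model of the Fukaya category, up to the normalization of $\psi(0)$. The new cases are those with $a>n$. For the quintic surface, for example,
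\[ W_\psi=-u_1u_2u_3u_4+\zeta q\textstyle\sum_ju_j^5+\gamma q^6\sum_ju_j^{10}\qquad(\gamma\in\C).\]
\end{example}

\begin{remark}
The higher coefficients of $\psi$ occur in the same degrees as the corrections in the generalized mirror transformation of Gromov--Witten theory \cite{Ji,Ir}. We do not compute them. The theorem holds for every choice of the auxiliary data in the construction of $\F(X)$, but we do not prove that $\psi$ is independent of that choice.
\end{remark}

\begin{remark}
Like \cite{G1,G2}, we work with a relative model of the Fukaya category. Its objects are supported on a class of branes which includes the anchored branes of \cite{Sh15}. Split-generation is proved, not assumed. We do not compare $\F(X)$ with the category of \cite{AFOOO}; such a comparison is \cite[Assumption 8.1.1]{Sh15}, and is stated as a conjecture in \cite{PS}.
\end{remark}

\subsection{The relative Fukaya category}

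To deal with spheres of negative Chern number we use a stabilizing divisor, following Cieliebak--Mohnke \cite{CM}; see \cite{CW,VWX,PS} for Lagrangian versions. Our divisor is a hyperbolic smoothing of a multiple of $D$, which makes every sphere bubble stable. We then put Hamiltonian perturbations on the sphere components, in the manner of \cite{RT,IP,Ge}. We normalize the area of a line to be $n$. Below this area nothing can bubble, and we arrange that the category modulo $q^n$ is given by the classical disk counts.

\subsection{The mirror superpotential}

We use the Lagrangian spheres of \cite{Sh11}, whose Floer algebra is known modulo $q^2$ from \cite{Sh15}. When $a>n$ the grading allows many higher deformations of this algebra, including curvature. We show that, up to equivalence, all of them except those in \eqref{eq:W} are obstructed. The idea of excluding deformations by an obstruction argument comes from \cite{G1}. The outcome is a solution of the weak Maurer--Cartan equation with potential $W_\psi$, and the functor of Cho--Hong--Lau \cite{CHL} carries the spheres to generators of the mirror category.

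\subsection{Split-generation}

We use Abouzaid's criterion \cite{Ab}. As in \cite{Sh15}, the point is that the top power of the hyperplane class acts non-trivially. We prove a quantitative form of this: there is a Hochschild cycle with no denominators whose image under the open--closed map has leading term a multiple of $q^{n-2}\cdot1$. Since $n-2<n$, the Cardy relation is needed only in the range where there is no bubbling.

Numbered references to \cite{Sh15} follow its arXiv version. Sign conventions are those of \cite{Se08}. The class of polynomials and series \eqref{eq:W} is preserved by $W\mapsto-W$, after rescaling the $u_j$ by a root of unity. So the overall sign convention for matrix factorizations plays no role.

\section{Graded $A_\infty$ algebras}\label{sec:alg}

\subsection{Grading data}

Let $e_1,\dots,e_n$ be the basis of $\Z^n$. For $I\subset[n]:=\{1,\dots,n\}$ put $e_I=\sum_{j\in I}e_j$, and put $\one=e_{[n]}$. Define
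\[ \G:=(\Z\oplus\Z^n)\big/\bigl\langle(2-2n,\one),\ (0,a(e_i-e_j))\bigr\rangle,\]
\[ \deg\theta_j=(-1,e_j),\qquad\deg u_j=(2,-e_j),\qquad\deg q=(2-2a,ae_1).\]
This is the grading of \cite[\S2.2]{Sh15}, with all the variables $r_j$ there set equal to $q$. We write $j$ for $(j,0)$, and define parity by the first coordinate. Then
\[ \G/\langle\deg q\rangle=\LL,\qquad \LL/\langle1\rangle=\Gamma:=(\Z/a)^n/\langle\one\rangle.\]
An element of $\Gamma$-degree zero is called \textbf{invariant}. The homomorphism $(j,y)\mapsto j+(2-\frac2n)\sum_iy_i$ defines the \textbf{rational degree}. It equals $2/n$ on $u_j$ and $2(n-a)/n\le0$ on $q$.

Let $R\subset\C[[q]]$ and $S\subset\C[[q,u_1,\dots,u_n]]$ be the spans of the homogeneous elements. Each graded piece of $S$ is $q$-adically complete, and is finite-dimensional modulo $q$. Let $A$ be the exterior algebra over $\C$ on $\theta_1,\dots,\theta_n$, with unit $e$. We abbreviate
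\[ U:=u_1\cdots u_n,\qquad v_j:=u_j^a,\qquad b^\circ:=\textstyle\sum_ju_j\theta_j .\]

\begin{lemma}\label{lem:deg}
\begin{enumerate}
\item A monomial $q^ku^p\theta^I$ of degree $2$ with $0\le k<n$ is one of $U$, $qv_j$, $u_iu_j\theta_i\theta_j$, or (if $n=4$) $\theta^{[4]}$.
\item If $q^k\theta^I$ has integer degree, then $n$ divides $k$.
\item $q^kv_j^i$ has degree $2$ only if $k=1+al$ and $i=1+l(a-n)$ for an integer $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unwinding the definition, $q^ku^p\theta^I$ has degree $j\in\Z$ if and only if there are $c\in\Z^n$ and $t\in\Z$ with
\[ \textstyle\sum_ic_i=k,\qquad e_I+ac-p=t\one,\qquad|I|+2k=j+2t.\]
In (2), reduction modulo $a$ gives $I=\emptyset$ or $[n]$, so $c$ is a multiple of $\one$. In (3) we get $t=al$, $c=ie_j+l\one$ and $k=1+t$, as required.

In (1) we have $t\ge-1$, with equality only if $k=0$ and $I=\emptyset$. Hence $ac_i=p_i+t-(e_I)_i\ge-1$, so $c\ge0$. If $k=0$ then $c=0$ and $p=e_I-t\one$. The cases $t=-1,0,1$ give $U$, $u_iu_j\theta_i\theta_j$ and $\theta^{[4]}$, and $t\ge2$ is impossible. If $1\le k<n$, then at least $n-k$ entries $c_i$ vanish, and for these $t=(e_I)_i-p_i\le1$. If $t=1$ then $n-k\le|I|=4-2k$, which is impossible. So $t=0$, $k=1$, $I=\emptyset$ and $p=ac$.
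\end{proof}

\subsection{Admissible algebras}

Consider a $\G$-graded curved $A_\infty$ structure $\mu=\mu_0+q\mu_1+\cdots$ on $\A=A\otimes R$, with strict unit $e$. For $b\in A\otimes S$ of degree $1$ with $b\equiv b^\circ$ mod $q$, put
\[ P(b):=\sum_{s\ge0}\mu^s(b,\dots,b).\]
Let $\mu_b$ be the structure obtained by inserting $b$ in all possible ways. For a Hochschild cochain $\phi$, write $\phi(b)=\sum_s\phi^s(b,\dots,b)$.

Suppose that $\mu_0^0=\mu_0^1=0$ and that $\mu_0^2$ is the exterior product. Then the last two monomials of Lemma \ref{lem:deg}(1) do not occur in $P(b^\circ)$, so
\begin{equation}\label{eq:low}
P(b^\circ)\equiv\bigl(\epsilon_0U+q\textstyle\sum_j\epsilon_jv_j\bigr)e\mod q^n
\end{equation}
for some constants $\epsilon_j$.

\begin{definition}
Such an algebra $\A$ is \textbf{admissible} if $\epsilon_0,\dots,\epsilon_n\in\{\pm1\}$.
\end{definition}

After rescaling the $\theta_j$ by roots of unity, we may assume that the right side of \eqref{eq:low} is $W_1e$, where
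\[ W_1:=-U+\zeta q\textstyle\sum_jv_j,\qquad\zeta^n=\pm1 .\]

For $I=\{i_1<\dots<i_p\}$, let $\Theta_I$ be the product $\partial_{i_1}b\cdot(\partial_{i_2}b\cdot(\cdots\partial_{i_p}b))$ formed with $\mu^2_b$. Here $\partial_j=\partial/\partial u_j$, and $\Theta_\emptyset=e$. As usual, we twist $\mu_b^1$ and $\mu_b^2$ by the parity signs which turn them into a differential and a product.

\begin{lemma}\label{lem:basis}
The $\Theta_I$ form a homogeneous $S$-basis of $A\otimes S$. If $P(b)\equiv We$ mod $q^k$, where $1\le k\le\infty$, then in this basis $\mu^1_b$ is, modulo $q^k$ and up to sign, the Koszul differential $\sum_j\partial_jW\cdot\partial/\partial\theta_j$.
\end{lemma}

\begin{proof}
Modulo $(q,u)$ we have $\Theta_I=\theta^I$. The determinant of the change of basis has degree zero, so it is $1$ modulo $q$, and is invertible. Now work modulo $q^k$. Differentiating $P(b)=We$ gives $\mu_b^1(\partial_jb)=\partial_jW\cdot e$. The curvature of $\mu_b$ is a multiple of the strict unit, so $\mu^1_b$ is a derivation of $\mu^2_b$. Induction on $|I|$ finishes the proof.
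\end{proof}

\subsection{A Koszul computation}

Let $C$ be the invariant part of $\C[u]\otimes A$. The Koszul differential of $W_1$ is $\delta_0+q\delta_1$, where $\delta_0$ and $\delta_1$ are the anticommuting Koszul differentials of $-U$ and $\zeta\sum v_j$ on $C$.

\begin{lemma}\label{lem:koszul}
The homology of $\delta_1$ acting on $H(C,\delta_0)$ is spanned by the functions $\sum_jv_j^i$, for $0\le i\le n-2$.
\end{lemma}

\begin{proof}
The description of $H(C,\delta_0)$ below is close to \cite[Lemma 3.5]{SS}. Put $\xi_j=u_j\theta_j$. Then
\[ \delta_0=-U\iota,\qquad\iota:=\textstyle\sum_j\partial/\partial\xi_j,\qquad\delta_1=a\zeta\sum_jv_j\,\partial/\partial\xi_j .\]
For $c\in\Z_{\ge0}^n$ let $Z(c)=\{j:c_j=0\}$. The monomials of $C$ are of two kinds:
\[ U^tv^c\xi^I\ \ (0\le t<a),\qquad\qquad U^{-1}v^c\xi^I\ \ (\emptyset\ne Z(c)\subset I).\]
The first kind span $C'=Q\otimes\bigwedge(\xi)$, where $Q=\C[U,v]/(U^a-v_1\cdots v_n)$. This is a subcomplex for both differentials. The second kind give a basis of $C''=C/C'$, on which $\delta_0=0$.

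Put $\eta_j=\xi_j-\xi_n$ for $j<n$. Since $\delta_0\eta_j=0$ and $\delta_0\xi_n=-U$, we have
\[ H(C',\delta_0)=Q_0\otimes\textstyle\bigwedge(\eta),\qquad Q_0:=\C[v]/(v_1\cdots v_n).\]
The connecting map sends $U^{-1}v^c\xi^I$ to $-v^c\iota(\xi^I)$. It is injective: $v^c\neq0$ in $Q_0$, and $\iota$ is injective on the multiples of $\xi_j$ for any $j\in Z(c)$. So there is an exact sequence
\[ 0\to C''\to Q_0\otimes\textstyle\bigwedge(\eta)\to H(C,\delta_0)\to0,\]
compatible with $\delta_1$ up to sign.

The middle term is the Koszul complex of the elements $v_j-v_n$ on the Cohen--Macaulay ring $Q_0$. They form a regular sequence, so its homology is $\C[v_n]/(v_n^n)$, in exterior degree $0$.

As a $\delta_1$-complex, $C''=M/M'$. Here $M$ is spanned by all $U^{-1}v^c\xi^I$ with $Z(c)\subset I$, and $M'$ by those with $Z(c)=\emptyset$. We have
\[ M\cong\bigotimes_j\bigl(\C[v_j]\xi_j\to v_j\C[v_j]\bigr),\qquad M'\cong\bigotimes_j\bigl(v_j\C[v_j]\xi_j\to v_j\C[v_j]\bigr).\]
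So $M$ is acyclic, and $H(M')$ is spanned by $U^{-1}v_1\cdots v_n$. Hence $H(C'',\delta_1)$ is spanned by $U^{-1}v_1\cdots v_{n-1}\xi_n$, which maps to $-v_n^{n-1}\neq0$. The homology we want is therefore $\C[v_n]/(v_n^{n-1})$, and in it $\sum_jv_j^i=nv_n^i$.
\end{proof}

\subsection{The Maurer--Cartan equation}

\begin{theorem}\label{thm:mc}
Let $\A$ be admissible. There are $b\in A\otimes S$ of degree $1$, with $b\equiv b^\circ$ mod $q^{n-1}$, and $\psi\in\C[[t]]$, with $\psi(0)=\zeta$, such that
\[ P(b)=W_\psi\,e.\]
If $a>n$, then $\psi$ is a polynomial of degree at most $(n-3)/(a-n)$.
\end{theorem}

\begin{proof}
Suppose that $k\ge n$, and that we have $b$ and $\psi$ with the stated properties, except that $P(b)=W_\psi e+o$ with $o\equiv0$ mod $q^k$. For $k=n$ we can take $b=b^\circ$ and $\psi=\zeta$, by \eqref{eq:low}. Expand in the basis $\Theta_I$:
\[ o=q^ko_k+q^{k+1}o_{k+1}+\cdots,\qquad o_i\in C .\]
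The $A_\infty$ equations give $\mu_b^1(P(b))=0$, and strict unitality gives $\mu^1_b(e)=0$. So $\mu^1_b(o)=0$. Since $W_\psi\equiv W_1$ mod $q^2$, Lemma \ref{lem:basis} yields
\[ \delta_0o_k=0,\qquad\delta_1o_k+\delta_0o_{k+1}=0 .\]
By Lemma \ref{lem:koszul},
\[ o_k=\delta_0y'+\delta_1y+f,\qquad\delta_0y=0,\]
where $f$ is a combination of the $\sum_jv_j^i$ with $i\le n-2$. By taking homogeneous components, we may assume that $q^{k-1}y$ and $q^ky'$ have degree $1$ and that $q^kf$ has degree $2$.

Put $b'=b-q^{k-1}y-q^ky'$. The terms of $P(b')$ which are nonlinear in $b'-b$ are divisible by $q^{2k-2}$, and $2k-2\ge k+1$. Hence
\[ P(b')\equiv P(b)-q^k(\delta_1y+\delta_0y')\equiv(W_\psi+q^kf)\,e\mod q^{k+1}.\]
By Lemma \ref{lem:deg}(3), either $f=0$, or $q^kf$ is a multiple of $q^{1+al}\sum_jv_j^{1+l(a-n)}$ with $l\ge1$ and $1+l(a-n)\le n-2$. Adding this term changes only the coefficient of $t^l$ in $\psi$. Thus we have passed from $k$ to $k+1$, and the process converges $q$-adically.
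\end{proof}

From now on we write $W=W_\psi$ and $b_0=b|_{u=0}$. Then $P(b_0)=0$, so $\A_{b_0}:=(A\otimes R,\mu_{b_0})$ is uncurved. By Lemma \ref{lem:deg}(2), $b_0\equiv0$ mod $q^n$.

\subsection{A Hochschild cycle}

Write $W=-U+q\sum_jh(v_j)$, where $h(t)=t\psi(q^at^{a-n})$. Put $p(t)=aq\,t\,h'(t)$, so that
\begin{equation}\label{eq:log}
u_j\partial_jW=-U+p(v_j).
\end{equation}

\begin{lemma}\label{lem:ell}
There is a homogeneous $R$-linear map $\ell:S\to R$, preserving the $\Gamma$-degree, which vanishes on the ideal $(\partial_1W,\dots,\partial_nW)$ and on a power of $(u)$, and satisfies
\[ \ell\bigl((\textstyle\sum_jv_j)^df\bigr)=n^df|_{u=0}\qquad\text{for all }f\in S.\]
\end{lemma}

\begin{proof}
The invariant subring of $S$ is topologically generated over $R$ by $U$ and the $v_j$, with the relation $U^a=v_1\cdots v_n$. Map it to $R[t]/(t^{n-1})$ by $v_j\mapsto t$ and $U\mapsto p(t)$. Both sides of the relation go to zero, so this is well defined.

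The invariant part of the Jacobian ideal is generated by the elements \eqref{eq:log} and the elements
\[ \Bigl(\prod_{i\ne j}u_i^{a-1}\Bigr)\partial_jW=-\prod_{i\neq j}v_i+aq\,U^{a-1}h'(v_j).\]
All of these go to zero, since $a-1\ge n-1$. Define $\ell$ by projecting to the invariant subring, applying this homomorphism, and taking the coefficient of $t^d$. The stated properties follow at once.
\end{proof}

\begin{proposition}\label{prop:cycle}
There is a homogeneous invariant Hochschild cycle $\alpha$ of $\A_{b_0}$, of finite length and with coefficients in $R$, whose reduction $\alpha_0$ modulo $q$ satisfies
\[ [\mu_1]^d\cap[\alpha_0]=\pm(n\zeta)^d\,[\theta^{[n]}]\quad\text{in }HH_*(\A/q).\]
Here $\theta^{[n]}$ is regarded as a chain of length zero.
\end{proposition}

\begin{proof}
We use the normalized Hochschild complex. Put $b_+=b-b_0\in(u)$ and
\[ z:=\sum_{s\ge0}\Theta_{[n]}\otimes b_+^{\otimes s},\qquad\alpha:=\ell(z).\]
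The chain $\alpha$ has finite length because $\ell$ kills a power of $(u)$.

In the boundary of $z$, the terms where $\mu_{b_0}$ is applied only to copies of $b_+$ insert $P(b)-P(b_0)=We$. They vanish in the normalized complex. The other terms add up to $\pm\sum_s\mu_b^1(\Theta_{[n]})\otimes b_+^{\otimes s}$. By Lemma \ref{lem:basis}, the coefficients of this chain lie in the Jacobian ideal, so $\ell$ kills it. Thus $\alpha$ is a cycle.

Now work modulo $q$. The cochain $\mu_1$ is a normalized cocycle with $\mu_1(b^\circ)=fe$, where $f=\zeta\sum v_j$. The cap product $\mu_1\cap z$ is formed by applying $\mu_0$ to a string containing $\Theta_{[n]}$ and one output of $\mu_1$. By strict unitality only $\mu_0^2$ contributes, so $\mu_1\cap z=\pm fz$. Applying this $d$ times and then applying $\ell$ gives $\pm(n\zeta)^dz|_{u=0}=\pm(n\zeta)^d\theta^{[n]}$.
\end{proof}

\section{Moduli spaces of disks}\label{sec:moduli}

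Transversality, gluing and orientations for smooth disks are as in \cite{Se08,CM,PS}. This section supplies the choice of perturbation data and the compactness argument, which are different in our setting.

\subsection{Branes}

The map $z_j\mapsto x_j=z_j^a$ is a branched cover $\phi:X\to\{\sum x_j=0\}\cong\CP^d$, with group $\Gamma$. Let $X^\circ\subset X\setminus D$ be the preimage of a large sublevel set of the K\"ahler potential on the pair of pants $\phi(X\setminus D)$. It is a Liouville domain. By \cite[\S3.5]{Sh15}, and averaging, there is a $\Gamma$-invariant K\"ahler form $\omega$ on $X$ which is pulled back from $\CP^d$ near $X^\circ$. Let $\lambda$ be the Liouville form. We scale $\omega$ so that
\begin{equation}\label{eq:stokes}
\omega(w)=\lambda(\partial w)+w\cdot D
\end{equation}
for every surface $w$ in $X$ with boundary in $X^\circ$. Thus $[\omega]=[D]=n\,c_1(\mathcal O(1))$.

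\begin{definition}\label{def:brane}
A \textbf{brane} is a closed exact Lagrangian submanifold $K$ in the interior of $X^\circ$, with a Pin structure and a $\Z/2(a-n)$-grading, such that $w\cdot D\in n\Z$ for all $w\in H_2(X,K)$.
\end{definition}

The last condition holds if $H_1(K)\to H_1(X\setminus D)$ vanishes. So it holds for the anchored branes of \cite{Sh15}. By \eqref{eq:stokes}, for any tame $J$:
\begin{equation}\label{eq:threshold}
\begin{gathered}
\text{a non-constant $J$-holomorphic sphere, or disk with}\\
\text{boundary on a brane, has $w\cdot D\ge n$.}
\end{gathered}
\end{equation}

\subsection{A hyperbolic stabilizing divisor}

Let $J_0$ be the complex structure of $X$.

\begin{lemma}\label{lem:Y}
There are $m>0$, a smooth $\Gamma$-invariant divisor $Y\subset X\setminus X^\circ$, and a $\Gamma$-invariant contractible $C^2$-neighbourhood $\J$ of $J_0$ among the tame almost-complex structures equal to $J_0$ outside $X^\circ$, such that:
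\begin{enumerate}
\item $w\cdot Y=m\,(w\cdot D)$ for every surface $w$ with boundary in $X^\circ$;
\item for $J\in\J$, no non-constant $J$-holomorphic sphere lies in $Y$, and every such sphere has at least three distinct points mapping to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
A general hypersurface of sufficiently high degree in $\CP^d$ is Kobayashi hyperbolic \cite{Br}, and so is its complement \cite{BD}. Take such a hypersurface of the form $\overline Y=\{(x_1\cdots x_n)^{m'}=g\}$, transverse to all strata of $\phi(D)$, with $g$ so small that $|g|<|x_1\cdots x_n|^{m'}$ on $\phi(X^\circ)$. Put $Y=\phi^{-1}(\overline Y)$ and $m=am'$. Then $Y$ is smooth. The ratio of the equations of $Y$ and $mD$ has a logarithm on $X^\circ$, which gives (1).

Since $\phi$ is finite, neither $Y$ nor $X\setminus Y$ contains a non-constant $J_0$-holomorphic image of $\C$. The same holds for $J$ close enough to $J_0$. For $Y$ this is clear, because $J=J_0$ near $Y$. Suppose it failed for $X\setminus Y$ along a sequence $J_\nu\to J_0$. Brody reparametrization would give $J_\nu$-holomorphic disks in $X\setminus Y$ converging to a non-constant $J_0$-holomorphic map $\C\to X$. By Hurwitz's theorem this map would lie in $Y$ or avoid $Y$, a contradiction. A sphere with at most two punctures contains a non-constant holomorphic image of $\C$, so (2) follows.
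\end{proof}

\subsection{Perturbation data}

Our domains are boundary-punctured disks, with boundary components labelled by branes. They have either one output, or two outputs and a distinguished input. The second kind define the coproduct $\Delta$ of \cite{Ab}. In that case we also allow inputs on the boundary arc between the outputs which does not contain the distinguished input, so that bounding cochains can be inserted there.

First choose Floer data, and consistent perturbation data on the disks with at least two punctures, as in \cite[\S\S8--9]{Se08}. We take the almost-complex structures in $\J$, and the Hamiltonians supported in the interior of $X^\circ$. We call these the \textbf{unmarked data}. Their solutions meet $D$ and $Y$ positively. By \eqref{eq:threshold}, no bubbling occurs in their moduli spaces with $w\cdot D<n$.

Put $N=mn$. Next consider domains with $k$ ordered interior marked points, and their Deligne--Mumford compactifications. Stable curves in these spaces have no automorphisms. Call a boundary node \textbf{light} if one of its two sides has no punctures and fewer than $N$ marked points. Otherwise call it \textbf{heavy}. The type of a node does not change when we smooth other nodes, or cut along another heavy node.

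We choose data $(H,J)$ on the compactified universal curves, including their sphere components. Here $J$ takes values in $\J$, and $H$ is a fibrewise one-form with values in the Hamiltonians whose vector field is tangent to $Y$. Along the boundary, $H$ vanishes on the labelling brane as usual. We omit the once-punctured disks with $k<N$, and we require:
\begin{itemize}
\item[(P1)] At punctures and heavy nodes the data are given by Floer data. They are consistent, in the sense of \cite[\S9i]{Se08}, with cutting along a heavy node, the marked points on each half being renumbered in order. Light nodes and interior nodes are ordinary nodes, across which the data extend smoothly.
\item[(P2)] If $k<N$, the data are pulled back from the unmarked data by forgetting the marked points. For a disk with two punctures this means that we use the Floer datum.
\end{itemize}
The pulled-back data satisfy (P1). Cutting along a heavy node never produces an omitted domain. So such data exist, by the usual induction on the dimension of the space of domains.

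For $k\ge N$ let $\mathcal M_k$ be the space of solutions $w$, with given asymptotics, which have $w\cdot Y=k$ and send all $k$ marked points to $Y$. The graph of $w$ is a holomorphic curve in the product of the domain with $X$, and there $Y$ defines an almost-complex hypersurface. By positivity of intersections \cite[Proposition 7.1]{CM}, $w$ meets $Y$ only at the marked points, and transversely.

\subsection{Gromov compactness}

\begin{proposition}\label{prop:compact}
For generic data, the spaces $\mathcal M_k$ of virtual dimension at most $1$ are regular. Those of dimension $0$ are finite. Those of dimension $1$ are compactified by pairs of rigid smooth disks, transverse to $Y$, which are joined at a Floer generator and share out the marked points. A member of the pair with fewer than $N$ marked points solves the unmarked equation, and has at least two punctures.
\end{proposition}

\begin{proof}
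The energy is bounded, by \eqref{eq:stokes} and the compactness of the space of domains. Consider a Gromov limit of a sequence $w_\nu$. Isolated intersections with $Y$ persist in $w_\nu$. So whenever a component not contained in $Y$ meets $Y$, it does so at a marked point or a node.

\emph{Step 1: unstable components.} An unstable sphere component would be non-constant and $J$-holomorphic for a fixed $J\in\J$. By Lemma \ref{lem:Y}(2) it would have three special points, which is absurd. An unstable disk component misses $Y$. By \eqref{eq:threshold} it can only be a Floer strip.

\emph{Step 2: light nodes.} At a light node, cut $w_\nu$ along a short arc. The side without punctures gives a class in $H_2(X,K)$, for some brane $K$. Its intersection number with $Y$ is its number of marked points, which lies strictly between $0$ and $N$. This contradicts Definition \ref{def:brane} and Lemma \ref{lem:Y}(1).

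So the limit is a union of \textbf{pieces} joined at Floer generators, each a single disk with trees of spheres attached. The virtual dimensions $i$ of the pieces add up to the total virtual dimension, minus the number of joins. It remains to show that every piece has $i\ge0$, and that a piece with a sphere component has $i\ge2$.

\emph{Step 3: pieces with at least $N$ marked points.} Every component is stable, so we can vary $H$ independently on open subsets of the components. For a component not contained in $Y$, we vary it away from $Y$. For a component contained in $Y$, we vary $H|_Y$, which is unconstrained. By the Sard--Smale argument, the first kind are regular as maps to $X$ and the second kind as maps to $Y$. The matching and tangency conditions are also cut out transversely; for the latter see \cite[\S6]{CM}.

Let the piece have $s$ spheres, of which $s_Y$ lie in $Y$. If $s_Y=0$, its stratum has dimension $i-2s$. Otherwise, consider a maximal connected union $T$ of components in $Y$. Suppose it has $|T|$ components and $k_T$ marked points. Suppose it is attached to the rest of the piece at $r_T$ nodes, where the neighbouring components meet $Y$ with multiplicities $m_1,\dots,m_{r_T}$. Counting the intersections of $w_\nu$ with $Y$ near $T$ gives
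\[ k_T=[T]\cdot Y+\textstyle\sum_jm_j .\]
Compared with the count $i-2s$, the dimension changes by:
\begin{itemize}
\item $-2|T|-2[T]\cdot Y$, because the components map to $Y$;
\item $+2(|T|-1)$, because the nodes within $T$ are matched in $Y$;
\item $+2k_T$, because the marked points on $T$ impose no condition;
\item $-2\sum_j(m_j-1)$, from the tangencies at the attaching nodes.
\end{itemize}
The sum is $2(r_T-1)$. Root the tree at the disk. Then $r_T-1$ of the attaching nodes lead away from the disk, each to a sphere not contained in $Y$, and no such sphere is counted twice. So $\sum_T(r_T-1)\le s-s_Y$, and the stratum has dimension at most $i-2s_Y$. In either case $i\ge0$, and $i\ge2$ if $s>0$.

\emph{Step 4: pieces with fewer than $N$ marked points.} By (P2) the disk solves the unmarked equation, with the same virtual dimension. The spheres are $J$-holomorphic, so they are constant by \eqref{eq:threshold}. A tree of constant spheres carries at least two marked points, so it is attached at a point where the disk is tangent to $Y$. For generic unmarked data, tangency to $Y$ has codimension $2$ (for strips one perturbs the Floer datum at a regular point \cite{FHS}). Again $i\ge0$, and $i\ge2$ if there is a sphere.

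Hence the only limits are the broken disks in the statement. The usual gluing theorem at Floer generators shows that each of them is a boundary point.
\end{proof}

\section{The relative Fukaya category}\label{sec:fuk}

\subsection{The definition}

The curved category $\F(X,D)$ has the branes as objects. Its morphism spaces are the free $\C[[q]]$-modules on the Floer generators. The coefficient of $q^j$ in a structure map is:
\begin{itemize}
\item for $j<n$, the signed count of rigid unmarked solutions with $w\cdot D=j$ (and zero in the case of $\mu^0$);
\item for $j\ge n$, the signed count of rigid points of $\mathcal M_{mj}$, divided by $(mj)!$.
\end{itemize}
A rigid unmarked solution with $w\cdot D=j$ has $(mj)!$ markings. There are $k!/(k_1!k_2!)$ ways to share out $k=k_1+k_2$ marked points. So Proposition \ref{prop:compact} gives the $A_\infty$ equations. Modulo $q$ we recover the exact Fukaya category.

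\begin{definition}
An object of $\F(X)$ is a brane $K$ with an element $b_K\in CF^1(K,K;\Lambda_+)$ such that $\sum_s\mu^s(b_K,\dots,b_K)=0$. The structure maps are obtained by inserting the $b_K$. They are defined over $\Lambda_0$, and we extend scalars to $\Lambda$.
\end{definition}

Cohomological unitality is checked in Section \ref{sec:gen}. The disks with two outputs, counted in the same way, define a morphism of bimodules $\Delta$ for each object $K$. It goes from the diagonal bimodule to the product $\mathcal Y^l_K\otimes\mathcal Y^r_K$ of the Yoneda modules, as in \cite{Ab}. The bimodule equations again follow from Proposition \ref{prop:compact}.

\subsection{The Lagrangian spheres}

Let $L$ be the immersed Lagrangian sphere in the pair of pants constructed in \cite{Sh11}; see also \cite[\S6.1]{Sh15}. Its Floer complex has generators $\theta^I$, for $I\subset[n]$. The generators $\theta^\emptyset$ and $\theta^{[n]}$ span $H^*(S^d)$. The others come from transverse double points and have non-zero $\Gamma$-degree. So the lifts $L_\gamma\subset X^\circ$, for $\gamma\in\Gamma$, are embedded, and they are simply connected. Thus they support branes.

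For a pair $(L_\gamma,L_\gamma)$ we use a small Hamiltonian extending a Morse function with two critical points. For distinct lifts we use the zero Hamiltonian. The group $\Gamma$ preserves $Y$ and $\J$, and acts freely on the set of lifts. So we can choose all data for tuples of lifts equivariantly, by choosing them on one tuple in each orbit. This gives a curved $A_\infty$ algebra
\[ \A^{geo}:=\bigoplus_{\gamma\in\Gamma}CF^*(L_0,L_\gamma)=A\otimes R .\]
It is $\G$-graded, by the index formula of \cite[\S4.4]{Sh15}. That formula depends only on the topological intersection numbers $w\cdot D_j$, and the marked points on $Y$ do not change the index. The graded lifts of $L$ are indexed by $\LL$, and their morphism spaces are the corresponding homogeneous parts of $\A^{geo}$.

Let $\beta$ be the Hochschild cocycle of $\A^{geo}/q$ which counts disks with $w\cdot D=1$ and one interior marked point on $D$, using data consistent at all boundary nodes. This is the first-order deformation class used in \cite{Sh15}.

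\begin{lemma}\label{lem:beta}
The coefficient of $q$ in the structure maps of $\A^{geo}$ is cohomologous to $\beta$.
\end{lemma}

\begin{proof}
This is the comparison made in \cite[Lemma 6.5.3]{Sh15}. A disk with $w\cdot D=1$ meets $D$ at exactly one point. So the coefficient of $q$ is the same count as $\beta$, but with data pulled back by forgetting the marked point. Interpolate between the two sets of data. The parametrized moduli spaces give the required coboundary, provided the marked point cannot approach a point of the boundary.

If it did, a long neck would separate it from all the punctures. On this neck the Hamiltonian term is small and the energy is bounded. So some arc across the neck maps into a Weinstein neighbourhood of the relevant $L_\gamma$. Cutting along this arc gives a class in $H_2(X,L_\gamma)$ with $w\cdot D=1$, contrary to Definition \ref{def:brane}.
\end{proof}

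\begin{proposition}\label{prop:adm}
There is an admissible algebra $\A$ and a $\G$-graded curved $A_\infty$ isomorphism $F:\A\to\A^{geo}$, with $F^0\equiv0$ mod $q^n$. Under it, $[\mu_1]$ corresponds to $[\beta]$.
\end{proposition}

\begin{proof}
We use the following results of Sheridan.
\begin{enumerate}
\item[(a)] \cite[Proposition 6.1.2]{Sh15}. The Floer algebra of $L$ in the pair of pants is minimal, with the exterior product, and $\mu^n(b^\circ,\dots,b^\circ)=\pm Ue$. The first-order deformation class $\alpha_j$ associated with the hyperplane $\phi(D_j)$ has Hochschild--Kostant--Rosenberg image $\alpha_j(b^\circ)=\pm u_je$.
\item[(b)] \cite[Lemma 4.6.6 and Theorem 5.2.6]{Sh15}. For a cover branched to order $a$ along the hyperplanes, the first-order deformation class associated with $D_j$ is the Yoneda power $\pm\alpha_j^a$.
\end{enumerate}
Statement (b) concerns only disks meeting $D$ once. It is proved for arbitrary orders of branching, with no condition on $c_1(X)$.

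The algebra $\A^{geo}/q$ is the algebra in (a). A graded formal diffeomorphism makes it strictly unital \cite[Lemma 2.1]{Se08}. The inclusion of normalized Hochschild cochains is then a quasi-isomorphism of DG Lie algebras. By \cite{GM}, the deformation $\A^{geo}$ is gauge equivalent to a normalized one. This gives a strictly unital algebra $\A$ and the isomorphism $F$. The term $F^0$ has degree $1$ and is divisible by $q$. By Lemma \ref{lem:deg}(2) it is divisible by $q^n$. Lemma \ref{lem:beta} identifies $[\mu_1]$ with $[\beta]$.

By (a), $\epsilon_0=\pm1$ in \eqref{eq:low}. Evaluation at $b^\circ$ carries the Yoneda product of the $\alpha_j$ to the product of functions. So by (b), $[\beta]$ has a normalized representative whose value at $b^\circ$ is $\sum_j\pm v_je$. A normalized coboundary changes this value by an element of the image of $\mu^1_{b^\circ}$. By Lemma \ref{lem:basis}, such an element has coefficients in the monomial ideal $(\partial_1U,\dots,\partial_nU)$, which contains no $v_j$. Hence $\epsilon_j=\pm1$ for all $j$.
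\end{proof}

Apply Theorem \ref{thm:mc} to $\A$. The image of $b_0$ under $F$ is a bounding cochain. It has degree $1$, so it is invariant, and defines a bounding cochain on each $L_\gamma$. It is divisible by $q^n$.

\begin{definition}
Let $\widetilde\A\subset\F(X)$ be the full subcategory of graded lifts of $L$ with these bounding cochains. It is isomorphic to the category of $\LL$-shifts of $\A_{b_0}\otimes_R\Lambda$. We write $\widetilde\A_R$ for its form over $R$.
\end{definition}

\subsection{Open--closed maps modulo $q^n$}

\begin{proposition}\label{prop:oc}
Let $K$ be an object of $\F(X)$. There are maps
\begin{gather*}
\OC:HH_*(\widetilde\A_R/q^n)\to H^{*+d}(X;R/q^n),\qquad
\CO:H^*(X)\to HH^*(\widetilde\A_R/q^n),\\
\CO_K:H^*(X)\to HF^*(K,K;\Lambda_0/q^n),
\end{gather*}
with the following properties.
\begin{enumerate}
\item $\OC(\CO(x)\cap\alpha)=\pm x\cup\OC(\alpha)$ for $x$ of even degree.
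\item $H(\mu)\circ HH_*(\Delta)=\pm\CO_K\circ\OC$, where $\mu:\mathcal Y^r_K\otimes_{\widetilde\A_R}\mathcal Y^l_K\to CF^*(K,K)$ is composition.
\item Modulo $\Lambda_+$, the class $\CO_K(1)$ is the unit. Modulo $q$, the map $\OC$ sends the top class of $H^*(L_\gamma)$ to the point class, up to sign.
\item $\CO([D])$ is represented by a cochain congruent to $q\beta$ modulo $q^2$.
\item $\OC$ is homogeneous for the rational degree.
\end{enumerate}
\end{proposition}

\begin{proof}
Modulo $q^n$, the operations $\mu$ and $\Delta$ are defined by the unmarked data. So we can use the disks with interior constraints, and the annuli, of \cite{Ab} and \cite[\S2]{Sh16}. We take all Hamiltonians supported in $X^\circ$ and all almost-complex structures in $\J$, and we count only curves with $w\cdot D<n$. The cochain $b_K$ is inserted along the boundary labelled $K$, as in \cite{Sh16}.

In those references, exactness or monotonicity serves to bound the energy and to control bubbling. Here the energy is bounded by \eqref{eq:stokes}. In a Gromov limit, every component with non-empty boundary has non-negative intersection number with $D$. By \eqref{eq:threshold}, there is therefore no non-constant sphere or disk bubble. So the moduli spaces have the boundary strata listed in those references, with all bubbling terms absent, and the quantum product reduces to the cup product. This gives the module property (1) and the Cardy relation (2).

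Property (3) is the standard statement in the exact Fukaya category. For (4), represent $[D]$ by $D$ itself. A disk through $D$ has $w\cdot D\ge1$, and the disks with $w\cdot D=1$ define $\beta$. Property (5) is the index formula: the rational degree of $q^n$ is $2(n-a)$, twice the Chern number of a line.
\end{proof}

\section{The $B$-model}

\subsection{Matrix factorizations}

Write $W=\sum_ju_jW_j$, with $W_j\in(u)^2$ homogeneous. The stabilization of the origin \cite{Dy} is
\[ \mathcal O_0:=\Bigl(A\otimes S,\ \sum_ju_j\theta_j+\sum_jW_j\,\partial/\partial\theta_j\Bigr).\]

\begin{lemma}\label{lem:Bgen}
The $\LL$-shifts of $\mathcal O_0\otimes_SS_\Lambda$ split-generate $MF^\LL(S_\Lambda,W)$.
\end{lemma}

\begin{proof}
We check that the critical point at the origin is isolated. The series $p(t)$ has $p(0)=0$ and $p'(0)=aq\zeta\neq0$, so it is invertible under composition over $\Lambda$. By \eqref{eq:log}, in the completed Jacobian ring all the $v_j$ equal a single element $t$, and $U=p(t)$. Hence $t^n=p(t)^a$. If $a>n$, then $1-p(t)^a/t^n$ is a unit in $\Lambda[[t]]$. If $a=n$, it is the non-zero scalar $1-(nq\psi(q^n))^n$. In both cases $t^n=0$, so every $u_j$ is nilpotent.

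The lemma is now the graded form of \cite[Theorem 4.1]{Dy}; see also \cite{PV}. We recall the argument. Some powers $u_j^M$ act null-homotopically on any factorization $E$. So $E$ is a summand of its tensor product with the Koszul complex of $u_1^M,\dots,u_n^M$. That product is built by cones from shifts of the tensor product of $E$ with the Koszul complex of $u_1,\dots,u_n$. The latter is the stabilization of the finite-dimensional complex $E/(u)E$, and so is a sum of shifts of $\mathcal O_0$.
\end{proof}

\subsection{The mirror functor}

\begin{proposition}\label{prop:B}
$D^\pi\widetilde\A\cong D^\pi MF^\LL(S_\Lambda,W)$.
\end{proposition}

\begin{proof}
We use the functor of \cite[Theorem 1.1]{CHL}. Put $E=A\otimes S$, with
\[ \delta_E(y)=\pm\sum\mu(b_0,\dots,b_0,y,b,\dots,b).\]
Since $P(b_0)=0$ and $P(b)=We$, this is a matrix factorization of $W$. The Yoneda formulas
\[ \Phi^s(x_s,\dots,x_1)(y)=\pm\mu^{s+1}_{b_0,\dots,b_0,b}(x_s,\dots,x_1,y)\]
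define a graded $A_\infty$ homomorphism $\Phi:\A_{b_0}\to\operatorname{End}_S(E)$. Its equations are the $A_\infty$ equations of $\A$, together with strict unitality.

Both $E$ and $\mathcal O_0$ have a distinguished element $e$ whose differential lies in $(u)$; for $E$ it is $\pm(b-b_0)$. So for $E_1,E_2\in\{E,\mathcal O_0\}$ there is a chain map
\[ ev:\operatorname{Hom}_S(E_1,E_2)\to E_2/(u)E_2,\qquad f\mapsto f(e).\]
We claim that it is a quasi-isomorphism. By $q$-adic completeness it suffices to check this modulo $q$. There both differentials vanish at $u=0$, and their linear parts are, up to sign, exterior multiplication by $b^\circ$. Filter by powers of $(u)$. The first differential in the spectral sequence is then that of the endomorphism complex of the Koszul complex of $u_1,\dots,u_n$. Its cohomology is mapped isomorphically onto $A$ by $ev$. This proves the claim.

Choose closed morphisms $E\to\mathcal O_0$ and $\mathcal O_0\to E$ of degree zero with $ev=e$. Both composites have $ev=e$, so they are homotopic to the identity. Thus $E\simeq\mathcal O_0$, and this persists over $S_\Lambda$.

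Over $S_\Lambda$, the same filtration shows that $ev$ is a quasi-isomorphism for $E_1=E_2=\mathcal O_0$. Through the equivalence just constructed, the same holds for $E_1=E_2=E$. By strict unitality, $ev\circ\Phi^1=\pm\mathrm{id}$. Hence $\Phi$ induces an $\LL$-graded quasi-isomorphism from $\A_{b_0}\otimes_R\Lambda$ to the endomorphism algebra of $E\otimes_SS_\Lambda$. Now take homogeneous parts and apply Lemma \ref{lem:Bgen}.
\end{proof}

\section{Split-generation}\label{sec:gen}

\subsection{The open--closed map hits $q^{n-2}$}

Transport the cycle of Proposition \ref{prop:cycle} to $\A^{geo}$ by $F$. It is invariant, so the sum of its lifts to $X$ is a homogeneous Hochschild cycle $\tilde\alpha$ of $\widetilde\A_R$. This is a cycle to all orders in $q$.

\begin{lemma}\label{lem:unit}
$\OC(\tilde\alpha)\equiv c\,q^d\cdot1$ mod $q^{d+1}$, for some $c\in\C^*$.
\end{lemma}

\begin{proof}
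Note that $d+1<n$, so Proposition \ref{prop:oc} applies. By parts (1) and (4) of it,
\[ \int_X[D]^d\cup\OC(\tilde\alpha)=\pm\int_X\OC\bigl(\CO([D])^d\cap\tilde\alpha\bigr)\equiv\pm q^d\int_X\OC\bigl(\beta^d\cap\tilde\alpha_0\bigr)\mod q^{d+1}.\]
By Propositions \ref{prop:cycle} and \ref{prop:adm}, $\beta^d\cap\tilde\alpha_0$ is a non-zero multiple of the sum of the top classes of the $L_\gamma$. By part (3), and equivariance, the last integral is non-zero modulo $q$. Since $\int_X[D]^d=an^d\ne0$, the $H^0$-component of $\OC(\tilde\alpha)$ is $cq^d$ modulo $q^{d+1}$, with $c\neq0$.

By part (5), $\OC(\tilde\alpha)$ is homogeneous, so it has the rational degree of $q^d$. A term $q^kx$ with $x\in H^i(X)$ and $k\le d$ therefore has $i=(d-k)\cdot2(n-a)/n\le0$. So there are no other terms modulo $q^{d+1}$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{prop:gen}
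$\F(X)$ is cohomologically unital, and $\widetilde\A$ split-generates it.
\end{proposition}

\begin{proof}
Let $K$ be an object. Applying $\Delta$ to $\tilde\alpha$ gives a cycle $z$ in $\mathcal Y^r_K\otimes_{\widetilde\A_R}\mathcal Y^l_K$, defined over $\Lambda_0$ to all orders. So $\mu(z)\in CF^*(K,K;\Lambda_0)$ is a cocycle. By Proposition \ref{prop:oc}(2) and Lemma \ref{lem:unit}, it is cohomologous to $\pm cq^d\,\CO_K(1)$ modulo $q^{d+1}$. Lifting the primitive to $\Lambda_0$, we can write
\[ \mu(z)-\mu^1(y)=\pm c\,q^d\,\varepsilon ,\]
where $\varepsilon\in CF^*(K,K;\Lambda_0)$ is congruent modulo $q$ to a representative of $\CO_K(1)$. The complex is torsion-free, so $\varepsilon$ is a cocycle. Modulo $\Lambda_+$ it represents the unit.

All morphism complexes are free of finite rank over the local ring $\Lambda_0$. Such a complex is contractible if it is acyclic modulo $\Lambda_+$. Hence left and right multiplication by $[\varepsilon]$ are bijections on the cohomology of all morphism spaces into and out of $K$. It follows that the solution $e_K$ of $[\varepsilon]\cdot e_K=[\varepsilon]$ is a two-sided unit, and that $[\varepsilon]$ is invertible.

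Over $\Lambda$, the image of
\[ H(\mu):H^*\bigl(\mathcal Y^r_K\otimes_{\widetilde\A}\mathcal Y^l_K\bigr)\to HF^*(K,K)\]
is an ideal. It contains $[\varepsilon]$, so it contains the unit. By \cite[Lemma 1.4]{Ab}, this implies that $K$ is split-generated by $\widetilde\A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:gen} and \ref{prop:B},
\[ D^\pi\F(X)\cong D^\pi\widetilde\A\cong D^\pi MF^\LL(S_\Lambda,W_\psi).\]
The properties of $\psi$ are given by Theorem \ref{thm:mc}. If $a\ge2n-2$ then $(n-3)/(a-n)<1$, so $\psi$ is constant.
\end{proof}

\end{document}
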